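\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\lmi}{\lambda_{\rm min}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\diag}{diag}

\title[The optimal constant in hyperbolic Kadison-Singer]{Hyperbolic polynomials and the asymptotically optimal constant in the Kadison-Singer problem}
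\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Br\"and\'en extended the partition theorem of Marcus, Spielman and Srivastava to hyperbolicity cones. For $k$ parts and vectors of trace at most $\epsilon$, the bounds in these theorems and in their later refinements have the form $1/k+2\sqrt{\epsilon/k}+O(\epsilon)$. We prove the bound $1/k+2\sqrt{(k-1)\epsilon}/k+O(\epsilon^{3/4})$, for all hyperbolic polynomials and all ranks. The coefficient of $\sqrt\epsilon$ is optimal for every $k$, already for matrices of rank one. In particular the worst-case discrepancy in Weaver's $KS_2$ problem is $(2+o(1))\sqrt\epsilon$, where the previous upper bound was $(2\sqrt2+o(1))\sqrt\epsilon$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

The Kadison-Singer problem \cite{KS} was reformulated by Weaver \cite{We} as a question about partitions of finite frames. In that form it was answered by the following theorem.

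\begin{theorem}[Marcus, Spielman and Srivastava \cite{MSS}]\label{MSSmain}
Let $k\geq2$, and let $A_1,\ldots,A_m$ be positive semidefinite hermitian matrices of rank at most one and trace at most $\epsilon$ whose sum is the identity. Then $[m]=\{1,\ldots,m\}$ has a partition $S_1\cup\cdots\cup S_k$ for which
$$
\Big\|\sum_{i\in S_j}A_i\Big\|\leq\frac{(1+\sqrt{k\epsilon})^2}{k},\qquad j\in[k].
$$
\end{theorem}

The bound was improved by Bownik, Casazza, Marcus and Speegle \cite{BCMS} for $k=2$, and by Ravichandran and Leake \cite{RL} for all $k$. Cohen \cite{Cohen} and Br\"and\'en \cite{Br} removed the restriction on the rank, and \cite[Theorem 1.3]{Br} applies to arbitrary hyperbolic polynomials. For matrices of rank at most $r$ and trace at most $\epsilon$, Xu, Xu and Zhu \cite{XXZ} sharpened Br\"and\'en's bound to
$$
\frac1k\left(\sqrt{1-\frac{k\epsilon}{kr-1}}+\sqrt{k\epsilon}\right)^2,\qquad \epsilon\leq\frac{(kr-1)^2}{k^2r}.
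$$
When $m$ is unrestricted, each of these bounds equals
\begin{equation}\label{old}
\frac1k+\frac2{\sqrt k}\sqrt\epsilon+O(\epsilon).
\end{equation}
To our knowledge, the recent algorithmic proofs \cite{Ban,EJ,JSS,Kat2,SY1} have not lowered the coefficient $2/\sqrt k$ either. The purpose of this paper is to show that the true coefficient is $2\sqrt{k-1}/k$, for matrices as well as for hyperbolic polynomials.

The paper is organized as follows. The remainder of this section contains the definitions and the statements of the results. Section~\ref{sbar} establishes differential inequalities for barrier functions on hyperbolicity cones, and Section~\ref{squad} a lemma on quadratic forms. In Section~\ref{sround} these are combined into a rounding theorem for fractional partitions. The upper bounds are deduced in Section~\ref{sproof}, and the matching lower bound is proved in Section~\ref{slow}.

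\medskip

Let $h\in\RR[x_1,\ldots,x_n]$ be homogeneous of degree $d\geq 1$. It is called \emph{hyperbolic} with respect to $\ee\in\RR^n$ if $h(\ee)\neq0$ and, for each $\xx\in\RR^n$, the zeros $\lambda_1(\xx),\ldots,\lambda_d(\xx)$ of $t\mapsto h(t\ee-\xx)$ are real. These zeros are the \emph{eigenvalues} of $\xx$ with respect to $\ee$. Their sum is denoted by $\tr(\xx)$, the number of nonzero ones by $\rk(\xx)$, the smallest by $\lmi(\xx)$, and the largest modulus by $\|\xx\|$. The open and closed \emph{hyperbolicity cones} are
$$
\Lambda_{++}=\{\xx:\lmi(\xx)>0\}\quad\mbox{and}\quad\Lambda_+=\{\xx:\lmi(\xx)\geq0\}.
$$
For the determinant on hermitian matrices, with $\ee=I$, all these notions have their usual meaning.

\begin{theorem}[G\aa rding \cite{Ga}]\label{garding}
If $h$ is hyperbolic with respect to $\ee$, then $\Lambda_{++}$ and $\Lambda_+$ are convex cones. Moreover $h$ is hyperbolic with respect to every $\ww\in\Lambda_{++}$, with the same cones.
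\end{theorem}

We write $\xx\preceq\yy$ if $\yy-\xx\in\Lambda_+$. Then $\|\xx\|\leq t$ if and only if $-t\ee\preceq\xx\preceq t\ee$, so $\|\cdot\|$ is a seminorm. For an integer $q\geq1$ and $\uu\in\Lambda_+$, put
$$
|\uu|_q=\frac{q+1}2\Big(\sum_{l=1}^d\lambda_l(\uu)^q\Big)^{1/q}.
$$
The most important case is $|\uu|_1=\tr(\uu)$. Our main result is the following. Parts of a partition are allowed to be empty.

\begin{theorem}\label{t1}
Let $k\geq2$ and $q\geq1$ be integers, let $\epsilon>0$, and let $p_1,\ldots,p_k$ be positive numbers with sum one. Suppose $h$ is hyperbolic with respect to $\ee$, and that $\uu_1,\ldots,\uu_m\in\Lambda_+$ satisfy
\begin{itemize}
\item[] $|\uu_i|_q\leq\epsilon$ for all $i\in[m]$, and
\item[] $\uu_1+\cdots+\uu_m\preceq\ee$.
\end{itemize}
Then $[m]$ has a partition $S_1\cup\cdots\cup S_k$ for which
\begin{equation}\label{new}
\Big\|\sum_{i\in S_j}\uu_i\Big\|\leq p_j+2\sqrt{p_j(1-p_j)\epsilon}+30\epsilon^{3/4}+1800\epsilon,\qquad j\in[k].
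\end{equation}
\end{theorem}

For $q=1$ and $p_j=1/k$ this improves on \eqref{old}, and the new coefficient cannot be lowered. To state this, let
$$
W_k(\epsilon)=\sup\ \min_{S_1,\ldots,S_k}\ \max_{j\in[k]}\Big\|\sum_{i\in S_j}\uu_i\Big\|.
$$
The minimum is over partitions, and the supremum is over all hyperbolic polynomials and all finite families in $\Lambda_+$ with sum $\ee$ and traces at most $\epsilon$.

\begin{theorem}\label{t2}
For $k\geq2$ and $0<\epsilon\leq1-1/k$,
\begin{equation}\label{lower}
W_k(\epsilon)\geq\frac1k+\frac{2\sqrt{k-1}}k\sqrt{\epsilon(1-\epsilon)}+\frac{k-2}k\epsilon.
\end{equation}
Consequently, with an absolute implied constant,
$$
W_k(\epsilon)=\frac1k+\frac{2\sqrt{k-1}}k\sqrt\epsilon+O(\epsilon^{3/4}).
$$
Both statements remain true if the supremum is restricted to hermitian matrices of rank at most one.
\end{theorem}

The new part of Theorem~\ref{t2} is the upper bound. In the hyperbolic setting the lower bound goes back to Br\"and\'en \cite{BrNotes}, who used Jacobi polynomials. For $k=2$ see also the work \emph{Two standard deviations are necessary for the Kadison--Singer problem} cited in \cite{Vag}, which we have not been able to consult. We include a short proof of \eqref{lower} for matrices.

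For signings there is a version without any condition on the sum.

\begin{theorem}\label{t3}
Suppose $h$ is hyperbolic, $q\geq 1$ is an integer, and $\uu_1,\ldots,\uu_m\in\Lambda_+$. Put $\epsilon=\max_i|\uu_i|_q$ and $\sigma=\big\|\sum_i|\uu_i|_q\,\uu_i\big\|^{1/2}$. Then there are signs $s_i\in\{-1,1\}$ for which
$$
\Big\|\sum_{i=1}^ms_i\uu_i\Big\|\leq2\sigma+60\sqrt{\sigma\epsilon}+3600\epsilon.
$$
\end{theorem}

For matrices of rank one and $q=1$ we have $\sigma^2=\|\sum_iA_i^2\|$. Here Kyng, Luh and Song \cite{KLS} proved the bound $4\sigma$, and Xie, Xu and Zhu \cite{XieXZ} the bound $3\sigma$. Theorem~\ref{t3} gives $(2+o(1))\sigma$ as $\epsilon/\sigma\to0$.

Larger values of $q$ weaken the trace hypothesis. If $\|\uu_i\|\leq\eta$ and $\rk(\uu_i)\leq r$, then the choice $q=1+\lfloor\log r\rfloor$ allows
$$
\epsilon=\tfrac32(2+\log r)\eta
$$
in Theorem~\ref{t1}, whereas the traces may be as large as $r\eta$. For matrices, logarithmic dependence on the rank was obtained in \cite{Kat3,SY2}, see also \cite{Ban}. Theorem~\ref{t1} extends it to all hyperbolicity cones.

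Our improvement is asymptotic. The constants in the error terms are not optimized, and \eqref{new} beats the earlier bounds only when $\epsilon$ is small in terms of $k$ (for $k=2$, $\epsilon\leq10^{-9}$ suffices). We have not been able to decide whether equality holds in \eqref{lower}, nor whether the error term can be replaced by $O(\epsilon)$.

The proof does not use interlacing families. It builds on the method of Ezeunala and Jiang \cite{EJ}, Kathuria \cite{Kat2}, and Song and Yue \cite{SY1}, in which each undecided vector carries a reserve proportional to a barrier function. We are closest to the version in Bansal's note \cite{Ban}, from which we take the use of a potential that is an explicit function of the slacks. That note also restricts to directions which fix the slacks to first order, and concludes by a trace count. The new ingredients are a trace count which loses nothing in the limit (Lemma~\ref{count}), the weight \eqref{weight}, and the doubling procedure in Theorem~\ref{round}, which deals with vectors whose barrier functions have become large.

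\section{Inequalities for barrier functions}\label{sbar}

From now on $h$, $\ee$ and $q$ are fixed. Let $\uu\in\Lambda_+$ have positive rank. For $\ww\in\Lambda_{++}$, let $\lambda_l(\uu;\ww)$ be the eigenvalues of $\uu$ with respect to $\ww$, and define the \emph{barrier function}
$$
a_\uu(\ww)=\frac{q+1}2\Big(\sum_{l=1}^d\lambda_l(\uu;\ww)^q\Big)^{1/q}.
$$
By Theorem~\ref{garding} these eigenvalues are nonnegative, and they are not all zero since $-\uu\notin\Lambda_+$. Their power sum is a rational function of $\ww$ whose denominator is a power of $h(\ww)$. Thus $a_\uu$ is positive and smooth on $\Lambda_{++}$. It is homogeneous of degree $-1$, and
\begin{equation}\label{values}
a_\uu(\ee)=|\uu|_q,\qquad a_\ee(\ww)\geq1/\lmi(\ww).
\end{equation}
For $q=1$ it is the familiar function $D_\uu h/h$, where $D_\uu$ is the directional derivative.

The inequalities that we need involve only three vectors at a time, so we may use the solution of the Lax conjecture.

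\begin{theorem}[Helton and Vinnikov \cite{HV}; Lewis, Parrilo and Ramana \cite{LPR}]\label{lax}
If $h$ has degree $d$ and is hyperbolic with respect to $\ww$, and $\uu,\vv\in\RR^n$, then there are real symmetric $d\times d$ matrices $U,V$ such that
$$
h(x\ww+y\uu+z\vv)=h(\ww)\det(xI+yU+zV).
$$
\end{theorem}

For matrices, Schatten norms were used as barrier functions in \cite{SY2}, and the upper bound for the second derivative below is computed in \cite[Lemma 5]{Ban}.

\begin{lemma}\label{barrier}
Let $\uu\in\Lambda_+$ have positive rank. The following hold on $\Lambda_{++}$.
\begin{enumerate}
\item $D_\vv^2a_\uu\geq2(D_\vv a_\uu)^2/a_\uu$ for all $\vv\in\RR^n$. Equivalently, $1/a_\uu$ is concave.
\item If $\vv\in\Lambda_+$ has positive rank, then
$$
0\leq-D_\vv a_\uu\leq a_\vv a_\uu\quad\mbox{and}\quad D_\vv^2a_\uu\leq2a_\vv\cdot(-D_\vv a_\uu).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
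Fix $\ww\in\Lambda_{++}$ and take $U,V$ from Theorem~\ref{lax}. Their eigenvalues are those of $\uu,\vv$ with respect to $\ww$, and we may assume $U=\diag(\lambda_1,\ldots,\lambda_d)$ with all $\lambda_i\geq0$. For small $t$,
$$
a(t):=a_\uu(\ww-t\vv)=\frac{q+1}2f(t)^{1/q},\quad\mbox{where }f(t)=\tr\big((U(I-tV)^{-1})^q\big).
$$
Expanding the inverse gives, at $t=0$,
$$
f'=q\tr(U^qV),\qquad f''=q\sum_{l=0}^qT_l,\qquad T_l=\tr(U^lVU^{q-l}V)=\sum_{i,j}\lambda_i^l\lambda_j^{q-l}V_{ij}^2.
$$
Hence
\begin{equation}\label{derivs}
\frac{a'}a=\frac{\tr(U^qV)}{\tr(U^q)},\qquad\frac{a''}a=\sum_{l=0}^q\frac{T_l}{\tr(U^q)}-(q-1)\Big(\frac{a'}a\Big)^2.
\end{equation}
By the Cauchy-Schwarz inequality, $T_l\geq\sum_i\lambda_i^qV_{ii}^2\geq\tr(U^qV)^2/\tr(U^q)$. Thus $a''/a\geq2(a'/a)^2$, which is (1).

In (2) the matrix $V$ is positive semidefinite and $(q+1)\|V\|\leq2a_\vv(\ww)$. Therefore $0\leq a'/a\leq\|V\|\leq a_\vv(\ww)$. By the weighted arithmetic-geometric mean inequality, $T_l\leq\tr(U^qV^2)\leq\|V\|\tr(U^qV)$. Now \eqref{derivs} gives $a''\leq(q+1)\|V\|a'\leq2a_\vv(\ww)a'$.
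\end{proof}

A concave function which is homogeneous of degree one is superadditive. Hence
\begin{equation}\label{shift}
a_\uu(\ww+t\ee)<|\uu|_q/t\qquad\mbox{for all }\ww\in\Lambda_{++}\mbox{ and }t>0.
\end{equation}

\section{A dimension bound for quadratic forms}\label{squad}

The next lemma will be used to show that a Hessian has a negative direction. We use the same letter for a quadratic form and for its symmetric bilinear form.

\begin{lemma}\label{count}
Let $M$ be a positive definite form on a finite-dimensional real vector space $E$, and let $E=\bigoplus_{i\in \mathcal I}E_i$ be an $M$-orthogonal decomposition with $k_i=\dim E_i\geq2$. Let $N$ be a positive semidefinite form on $E$, let $V\subseteq E$ be a subspace, and let $\kappa,\rho\in[0,1]$ and $\beta\geq0$. Suppose that
\begin{itemize}
\item[(a)] $N\geq M$ on $V$;
\item[(b)] on each $E_i$ we have $N\leq\kappa M+Q_i$, where $Q_i$ is a positive semidefinite form on $E_i$ whose trace with respect to $M$ is at most $\beta k_i$;
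\item[(c)] each $E_i$ contains a vector $\ff_i$ such that $M(\ff_i)=1$ and $M(\ff_i,\yy)^2\leq\rho^2N(\yy)$ for all $\yy\in V$.
\end{itemize}
Then
$$
\dim V\leq\Big(\frac{1+\kappa}2+\rho+\beta\Big)\sum_{i\in \mathcal I}(k_i-1).
$$
\end{lemma}

\begin{proof}
By (a), $V$ has an $N$-orthonormal basis $\{\yy_s\}$. Extend $\ff_{i1}=\ff_i$ to an $M$-orthonormal basis $\ff_{i1},\ldots,\ff_{ik_i}$ of $E_i$. Expanding the first argument of $N$ in these bases, we get
\begin{equation}\label{traceid}
\dim V=\sum_sN(\yy_s,\yy_s)=\sum_{i,l}\sum_sM(\ff_{il},\yy_s)N(\ff_{il},\yy_s).
\end{equation}
For any linear functional $L$, the sum $\sum_sL(\yy_s)^2$ is the least $C\geq 0$ such that $L(\yy)^2\leq CN(\yy)$ on $V$. By (a) and (c), $\sum_sM(\ff_{il},\yy_s)^2$ is therefore at most $1$, and it is at most $\rho^2$ when $l=1$. In the same way, since $N$ is positive semidefinite on all of $E$,
$$
\Big(\sum_sN(\ff_{il},\yy_s)^2\Big)^{1/2}\leq N(\ff_{il})^{1/2}\leq\frac{1+N(\ff_{il})}2\leq\frac{1+\kappa+Q_i(\ff_{il})}2.
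$$
By the Cauchy-Schwarz inequality, the index $i$ contributes at most
$$
(k_i-1+\rho)\frac{1+\kappa}2+\frac{\beta k_i}2\leq(k_i-1)\Big(\frac{1+\kappa}2+\rho+\beta\Big)
$$
to \eqref{traceid}, where we used $k_i\geq2$.
\end{proof}

\section{Rounding fractional partitions}\label{sround}

Throughout this section $\uu_1,\ldots,\uu_m\in\Lambda_+$ have positive rank. For $\gamma>0$ and $0\leq x\leq1$, define
\begin{equation}\label{weight}
\chi(x)=\sqrt{\gamma^2+x(1-x)},\qquad\phi(x)=\gamma+\chi(x),\qquad\psi(x)=\phi(x)^2.
\end{equation}
For small $\gamma$, the weight $\psi(x)$ is slightly larger than the variance $x(1-x)$ of a Bernoulli variable. The graph of $\phi$ is an arc of a circle of radius $R=\sqrt{\gamma^2+1/4}$, and
\begin{equation}\label{circle}
1+\phi'^2=\frac{R^2}{\chi^2},\qquad-\phi''=\frac{R^2}{\chi^3},\qquad|\psi'|\leq\frac\phi\chi,\qquad\gamma\leq\chi\leq R.
\end{equation}
Put
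$$
\beta=\frac\gamma{(4+6\gamma)(1+4\gamma)},\qquad\kappa=\frac R{R+\gamma},\qquad\rho=4\sqrt2R\beta.
$$
Then $1/2\leq\chi/\phi\leq\kappa$. Since $R<\gamma+1/2$, we have $1+4\sqrt2R<4+6\gamma$, and so
\begin{equation}\label{gap}
\rho+\beta<\frac\gamma{1+4\gamma}<\frac\gamma{2(R+\gamma)}=\frac{1-\kappa}2.
\end{equation}
We add a subscript $\gamma$ when the parameter needs to be displayed.

\begin{definition}
Let $\bb_1,\ldots,\bb_k\in\RR^n$. A matrix $\alpha\in[0,1]^{m\times k}$ is \emph{admissible} if
$$
\ww_j(\alpha):=\bb_j-\sum_{i=1}^m\alpha_{ij}\uu_i\in\Lambda_{++}\qquad\mbox{for all }j\in[k].
$$
The \emph{slack} of row $i$ of an admissible matrix is
$$
G_i(\alpha)=\sum_{j=1}^k\alpha_{ij}-1-\sum_{j:\,\alpha_{ij}>0}\psi(\alpha_{ij})\,a_{\uu_i}(\ww_j(\alpha)).
$$
Row $i$ is \emph{decided} if one of its entries equals $1$. It is \emph{settled} if it is decided, or if
\begin{equation}\label{settled}
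\sum_{j=1}^k\alpha_{ij}-1\geq\beta\sum_{j:\,\alpha_{ij}>0}\psi(\alpha_{ij}).
\end{equation}
\end{definition}

Whether a row is settled depends only on $\gamma$ and on the entries of that row. The function $G_i$ is upper semicontinuous, since a positive term disappears from the subtracted sum when an entry becomes zero.

\begin{lemma}\label{engine}
Let $\alpha^0$ be admissible, and let $\mathcal I\subseteq[m]$ be a nonempty set of rows with positive slack. Then there is an admissible matrix $\alpha$, equal to $\alpha^0$ in the rows outside $\mathcal I$, in which all rows in $\mathcal I$ have positive slack and at least one of them is settled.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of admissible matrices which agree with $\alpha^0$ outside $\mathcal I$ and satisfy $G_i>0$ for all $i\in \mathcal I$. On $\Omega$ consider the lower semicontinuous function
$$
\Phi(\alpha)=\sum_{j=1}^ka_\ee(\ww_j(\alpha))-\sum_{i\in \mathcal I}\log G_i(\alpha).
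$$
We have $G_i\leq k$. By \eqref{values}, the numbers $\lmi(\ww_j)$ and $G_i$, $i\in\mathcal I$, are therefore bounded away from zero on each sublevel set of $\Phi$. By semicontinuity the sublevel sets are compact, so $\Phi$ attains its minimum at some $\alpha\in\Omega$. We assume that no row of $\alpha$ in $\mathcal I$ is settled, and derive a contradiction.

For $i\in \mathcal I$ let $J_i=\{(i,j):\alpha_{ij}>0\}$ and $k_i=|J_i|$, and let $J=\bigcup_{i\in \mathcal I}J_i$. The entries of row $i$ are smaller than $1$ and their sum exceeds $1$, so $k_i\geq2$. We vary only the entries indexed by $J$. As a function of these, $\Phi$ is smooth near $\alpha$ and has an unconstrained local minimum there.

For $\nu=(i,j)\in J$, let $a_\nu$ be the function $a_{\uu_i}(\ww_j(\cdot))$, and let $\partial_\nu=\partial/\partial\alpha_{ij}$. Define the \emph{constants} $\mu_\nu=\mu_i=1/G_i(\alpha)$, $\psi_\nu=\psi(\alpha_{ij})$, $\psi'_\nu=\psi'(\alpha_{ij})$, and similarly for $\phi$ and $\chi$. Introduce the function
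$$
H=\sum_{j=1}^ka_\ee(\ww_j(\cdot))+\sum_{\nu\in J}\mu_\nu\psi_\nu a_\nu.
$$
From now on all functions and derivatives are evaluated at $\alpha$. Since row $i\in \mathcal I$ has positive slack and is not settled,
\begin{equation}\label{small}
s_i:=\sum_{\nu\in J_i}\psi_\nu a_\nu<\beta\sum_{\nu\in J_i}\psi_\nu\leq\beta k_i(R+\gamma)^2.
\end{equation}

The equation $\partial_\nu\Phi=0$ reads $\partial_\nu H=\mu_\nu(1-\psi'_\nu a_\nu)$. For $\nu=(i,j)$, the operator $\partial_\nu$ acts as $-D_{\uu_i}$ on functions of $\ww_j$, and it annihilates functions of $\ww_{j'}$ for $j'\neq j$. Since $H$ is a positive combination of barrier functions, Lemma~\ref{barrier}~(2) gives
\begin{equation}\label{first}
\psi'_\nu a_\nu\leq1,\qquad\tfrac12\partial_\nu^2H\leq\mu_\nu a_\nu(1-\psi'_\nu a_\nu),\qquad0\leq\partial_\nu a_\nu\leq a_\nu^2.
\end{equation}

Let $E=\RR^J$, $E_i=\RR^{J_i}$ and
$$
V=\{\yy\in E:D_\yy G_i=0\mbox{ for all }i\in \mathcal I\},\quad\mbox{so that }\dim V\geq\sum_{i\in \mathcal I}(k_i-1).
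$$
Define quadratic forms on $E$ by
\begin{align*}
N(\yy)&=\tfrac12D_\yy^2H+\sum_{\nu\in J}\mu_\nu\big(\psi'_\nu y_\nu D_\yy a_\nu+\phi_\nu'^2a_\nu y_\nu^2\big),\\
M(\yy)&=\sum_{\nu\in J}c_\nu y_\nu^2,\qquad c_\nu=-\mu_\nu a_\nu\phi_\nu\phi''_\nu=\frac{\mu_\nu a_\nu\phi_\nu R^2}{\chi_\nu^3}>0.
\end{align*}
By Lemma~\ref{barrier}~(1), $\frac12D_\yy^2H\geq\sum_\nu\mu_\nu\phi_\nu^2(D_\yy a_\nu)^2/a_\nu$. Since $\psi'=2\phi\phi'$, it follows that
\begin{equation}\label{square}
N(\yy)\geq\sum_{\nu\in J}\frac{\mu_\nu}{a_\nu}\big(\phi_\nu D_\yy a_\nu+\phi'_\nu a_\nu y_\nu\big)^2\qquad\mbox{for all }\yy\in E.
\end{equation}
In particular $N$ is positive semidefinite. We now verify the three conditions in Lemma~\ref{count}.

\smallskip
(a). If $\yy\in V$, then $D_\yy^2\log G_i=\mu_iD_\yy^2G_i$. Using $\psi''/2=\phi'^2+\phi\phi''$ and the minimality of $\alpha$, we get
$$
0\leq\tfrac12D_\yy^2\Phi=\tfrac12D_\yy^2H+\sum_{\nu\in J}\mu_\nu\big(\psi'_\nu y_\nu D_\yy a_\nu+\tfrac12\psi''_\nu a_\nu y_\nu^2\big)=N(\yy)-M(\yy).
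$$

\smallskip
(b). The form $N$ does not couple entries from different columns, so its restriction to $E_i$ is diagonal. Let $\one_\nu$ be the standard basis vector indexed by $\nu$. By \eqref{first},
\begin{align*}
N(\one_\nu)&\leq\mu_\nu a_\nu(1+\phi_\nu'^2)-\mu_\nu\psi'_\nu(a_\nu^2-\partial_\nu a_\nu)\\
&\leq\mu_\nu a_\nu\big(1+\phi_\nu'^2+|\psi'_\nu|a_\nu\big).
\end{align*}
By \eqref{circle} and $\chi/\phi\leq\kappa$,
$$
\frac{N(\one_\nu)}{c_\nu}\leq\frac{\chi_\nu}{\phi_\nu}+\frac{\chi_\nu^2a_\nu}{R^2}\leq\kappa+\frac{\psi_\nu a_\nu}{(R+\gamma)^2}.
$$
We may thus take $Q_i(\yy)=(R+\gamma)^{-2}\sum_{\nu\in J_i}\psi_\nu a_\nu c_\nu y_\nu^2$. Its trace with respect to $M$ is $s_i/(R+\gamma)^2$, which is at most $\beta k_i$ by \eqref{small}.

\smallskip
(c). Let $L_i(\yy)=\sum_{\nu\in J_i}(1-\phi_\nu\phi'_\nu a_\nu)y_\nu$. The equation $D_\yy G_i=0$ may be written as
$$
L_i(\yy)=\sum_{\nu\in J_i}\phi_\nu\big(\phi_\nu D_\yy a_\nu+\phi'_\nu a_\nu y_\nu\big).
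$$
By \eqref{square} and the Cauchy-Schwarz inequality,
\begin{equation}\label{leak}
L_i(\yy)^2\leq\frac{s_i}{\mu_i}N(\yy)\qquad\mbox{for all }\yy\in V.
\end{equation}
By \eqref{first}, $1-\phi_\nu\phi'_\nu a_\nu\geq1/2$. Hence $L_i=Z_iM(\ff_i,\cdot)$, where $\ff_i\in E_i$, $M(\ff_i)=1$ and
$$
Z_i^2=\sum_{\nu\in J_i}\frac{(1-\phi_\nu\phi'_\nu a_\nu)^2}{c_\nu}\geq\frac1{4\mu_iR^2}\sum_{\nu\in J_i}\frac{\chi_\nu^3}{\phi_\nu a_\nu}\geq\frac1{32\mu_iR^2}\sum_{\nu\in J_i}\frac{\psi_\nu}{a_\nu}.
$$
The last step uses $\chi\geq\phi/2$. By the Cauchy-Schwarz inequality and \eqref{small},
$$
\sum_{\nu\in J_i}\frac{\psi_\nu}{a_\nu}\geq\frac1{s_i}\Big(\sum_{\nu\in J_i}\psi_\nu\Big)^2\geq\frac{s_i}{\beta^2}.
$$
Thus $Z_i^2\geq s_i/(\mu_i\rho^2)$, and (c) follows from \eqref{leak}.

\smallskip
Lemma~\ref{count} and \eqref{gap} now give $\dim V<\sum_{i\in \mathcal I}(k_i-1)$, a contradiction.
\end{proof}

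A settled row need not be decided. However, the excess in \eqref{settled} allows us to continue with a larger value of $\gamma$, after a shift of the vectors $\bb_j$.

\begin{theorem}\label{round}
Let $\gamma>0$, and suppose $|\uu_i|_q\leq\epsilon$ for all $i$. Suppose that for $\bb_1,\ldots,\bb_k$ there is an admissible matrix in which every row is decided or has positive slack. Then $[m]$ has a partition $S_1\cup\cdots\cup S_k$ for which
$$
\sum_{i\in S_j}\uu_i\preceq\bb_j+\Big(\frac{54}\gamma+1784\Big)\epsilon\,\ee,\qquad j\in[k].
$$
\end{theorem}

\begin{proof}
Apply Lemma~\ref{engine} repeatedly, each time with $\mathcal I$ the set of rows that are not settled. This set shrinks at each step, and its rows keep a positive slack. We arrive at an admissible matrix $\alpha$ in which all rows are settled. Note that
$$
1/\beta=4/\gamma+22+24\gamma.
$$

Suppose first that $\gamma\geq7$. Then $\psi\geq4\gamma^2\geq1/\beta$. The right-hand side of \eqref{settled} is thus at least the number of positive entries in the row, so \eqref{settled} cannot hold. Hence all rows are decided. Place each $i$ in a part $S_j$ for which $\alpha_{ij}=1$. Then
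$$
\sum_{i\in S_j}\uu_i\preceq\sum_{i=1}^m\alpha_{ij}\uu_i\preceq\bb_j.
$$

If $\gamma<7$, add $(4\epsilon/\beta_\gamma)\ee$ to each $\bb_j$. The matrix $\alpha$ remains admissible, and by \eqref{shift} we now have $a_{\uu_i}(\ww_j)<\beta_\gamma/4$ for all $i$ and $j$. Since $\psi_{2\gamma}\leq4\psi_\gamma$, each row that satisfies \eqref{settled} for the parameter $\gamma$ has positive slack for the parameter $2\gamma$. So the hypothesis of the theorem holds for $2\gamma$ and the shifted vectors, and we repeat the argument until the parameter is at least $7$.

It remains to add up the shifts, which occur at the values $\gamma_l=2^l\gamma<7$, $l\geq 0$. At most five of these lie in $[1/4,7)$. If $s\geq1$ of them are smaller than $1/4$, then $s\leq2^{s-1}<1/(4\gamma)$. Therefore
$$
\sum_l\frac4{\beta_{\gamma_l}}=\sum_l\Big(\frac{16}{\gamma_l}+88+96\gamma_l\Big)\leq\frac{32}\gamma+88\Big(5+\frac1{4\gamma}\Big)+96\cdot14=\frac{54}\gamma+1784,
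$$
which proves the theorem.
\end{proof}

\section{Proof of the main theorem}\label{sproof}

It remains to choose the initial matrix in Theorem~\ref{round}. Vectors of rank zero have seminorm zero and may be assigned arbitrarily. In both proofs below we therefore assume that all $\uu_i$ have positive rank and that $m\geq1$.

\begin{proof}[Proof of Theorem~\ref{t1}]
Put
$$
\gamma=4\epsilon^{1/4},\qquad g_j=p_j(1-p_j),\qquad\tau_j=\sqrt\epsilon\,\big(\sqrt{g_j}+2\gamma+\sqrt\epsilon\big).
$$
If $p_j+\tau_j\geq1$ for some $j$, then \eqref{new} holds with $S_j=[m]$ and the other parts empty. Otherwise let
$$
\alpha_{ij}=p_j+\tau_j,\qquad\bb_j=\tau_j\ee+(p_j+\tau_j)\sum_{i=1}^m\uu_i\preceq(p_j+2\tau_j)\ee.
$$
Then $\ww_j(\alpha)=\tau_j\ee$, so $\alpha$ is admissible and $a_{\uu_i}(\ww_j)\leq\epsilon/\tau_j$. Moreover
$$
\gamma^2+\alpha_{ij}(1-\alpha_{ij})\leq\gamma^2+g_j+\tau_j<\big(\gamma+\sqrt{g_j}+\sqrt\epsilon\big)^2,
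$$
so that $\phi(\alpha_{ij})<\tau_j/\sqrt\epsilon$. It follows that $\psi(\alpha_{ij})a_{\uu_i}(\ww_j)<\tau_j$. Since $\sum_j\alpha_{ij}-1=\sum_j\tau_j$, every row has positive slack. Theorem~\ref{round} provides a partition with
\begin{align*}
\Big\|\sum_{i\in S_j}\uu_i\Big\|&\leq p_j+2\tau_j+\frac{54\epsilon}\gamma+1784\epsilon\\
&=p_j+2\sqrt{g_j\epsilon}+\frac{59}2\epsilon^{3/4}+1786\epsilon,
\end{align*}
and \eqref{new} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
Let $k=2$, $\gamma=4\sqrt{\epsilon/\sigma}$ and $t=(1/2+2\gamma)\sigma$. For $j=1,2$ put
$$
\alpha_{ij}=\min\Big\{1,\ \frac12+\frac{t|\uu_i|_q}{\sigma^2}\Big\},\qquad\bb_j=t\ee+\sum_{i=1}^m\alpha_{ij}\uu_i\preceq2t\ee+\frac12\sum_{i=1}^m\uu_i.
$$
We have $\ww_j(\alpha)=t\ee$ and $\phi\leq R+\gamma<t/\sigma$. Hence $\psi(\alpha_{ij})a_{\uu_i}(\ww_j)<t|\uu_i|_q/\sigma^2$, and each row is decided or has positive slack. Take the partition given by Theorem~\ref{round}, and let $s_i=1$ on $S_1$ and $s_i=-1$ on $S_2$. The inequalities for $S_1$ and $S_2$ give
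$$
\pm\sum_{i=1}^ms_i\uu_i\preceq\Big(4t+\frac{108\epsilon}\gamma+3568\epsilon\Big)\ee=\big(2\sigma+59\sqrt{\sigma\epsilon}+3568\epsilon\big)\ee,
$$
as required.
\end{proof}

\section{Sharpness of the bound}\label{slow}

We use two standard facts about a Haar distributed unitary $m\times m$ matrix $U$. Fix $0<\theta<1$, let $P_0$ be a coordinate projection of rank $\lfloor\theta m\rfloor$, and put $P=UP_0U^*$. Denote by $P_S$ the principal submatrix of $P$ indexed by $S$.

\begin{enumerate}
\item If $|S|=\lceil m/k\rceil$ and $m\to\infty$, then the expected empirical eigenvalue distribution of $P_S$ converges weakly to a measure whose support contains the point
$$
t(\theta)=\Big(\sqrt{(1-\theta)/k}+\sqrt{\theta(1-1/k)}\Big)^2,
$$
see \cite{Wa,Col}.
\item If a real function $F$ on the unitary group is $L$-Lipschitz for the Hilbert-Schmidt norm, and $m\geq3$, then
$$
\PP\big[|F(U)-\EE F(U)|\geq s\big]\leq2\exp(-cms^2/L^2)
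$$
for all $s>0$, where $c>0$ is an absolute constant, see \cite[Theorem 5.17]{Me}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{t2}]
Let $0<\theta<\epsilon$ and $0<t<t(\theta)$. Write $P=X^*X$, where $X$ has $\lfloor\theta m\rfloor$ orthonormal rows. Let $v_1,\ldots,v_m$ be the columns of $X$, and put $A_i=v_iv_i^*$. Then
$$
\sum_{i=1}^mA_i=I,\qquad\tr(A_i)=P_{ii},\qquad\Big\|\sum_{i\in S}A_i\Big\|=\|P_S\|.
$$
Each $P_{ii}$ is a $2$-Lipschitz function of $U$ with mean at most $\theta$. By (2), the probability that all traces are at most $\epsilon$ tends to one.

For $|S|=\lceil m/k\rceil$ let $F_S=m^{-1}\sum_\lambda\max\{\lambda-t,0\}$, where the sum is over the eigenvalues of $P_S$. By the Hoffman-Wielandt inequality, $F_S$ is $(2/\sqrt m)$-Lipschitz in $U$. Its mean does not depend on $S$, and has a positive limit by (1). By (2) there is a constant $c'>0$ such that $\PP[F_S=0]\leq2\exp(-c'm^2)$ for all large $m$. There are at most $2^m$ sets $S$, so with probability tending to one $\|P_S\|>t$ for all of them.

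Every partition of $[m]$ into $k$ parts has a part which contains such a set. Hence $W_k(\epsilon)\geq t$, even when the supremum is restricted to matrices of rank at most one. Letting $t\to t(\theta)$ and $\theta\to\epsilon$, we obtain $W_k(\epsilon)\geq t(\epsilon)$, which is \eqref{lower}. The asymptotic formula follows from \eqref{lower} and Theorem~\ref{t1} with $q=1$ and $p_j=1/k$.
\end{proof}

\end{document}
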